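# Optimal coresets for Gaussian and Laplacian kernel density estimates in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set in $\mathbb R^d$ has a subset of size $O(\sqrt d/\varepsilon)$ whose Gaussian kernel density estimate is uniformly within $\varepsilon$ of the original one. The constant is absolute, the subset is unweighted, and nothing is assumed about the diameter or the bandwidth. The same holds for the Laplacian kernel and for a class containing all Matérn kernels. For the Gaussian and Laplacian kernels this matches the lower bound of Phillips and Tai, so the optimal size is $\Theta(\min\{\sqrt d/\varepsilon,\,1/\varepsilon^2\})$.

## 1. Introduction

For a finite set $P\subset\mathbb R^d$ and a kernel $K$, put $\mathrm{kde}_P(y)=|P|^{-1}\sum_{p\in P}K(p-y)$. A subset $P'\subseteq P$ is an *$\varepsilon$-coreset*, or $\varepsilon$-sample, if $\|\mathrm{kde}_P-\mathrm{kde}_{P'}\|_\infty\le\varepsilon$.

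Joshi, Kommaraju, Phillips and Venkatasubramanian [1] proved that an $\varepsilon$-sample for balls is an $\varepsilon$-coreset for every normalized radially decreasing kernel. They used this to compress inputs to the kernel distance. Their size bounds have since been improved as follows.

| Source | Size | Setting |
|---|---|---|
| Joshi et al. [1] | $O(d/\varepsilon^2)$ and $\tilde O_d(\varepsilon^{-2d/(d+1)})$ | radially decreasing |
| Phillips [2] | $\tilde O_d(\varepsilon^{-2d/(d+2)})$ | Lipschitz |
| Lacoste-Julien et al. [3] | $O(1/\varepsilon^2)$ | positive definite |
| Phillips–Tai [4] | $O(\varepsilon^{-1}\sqrt{d\log(1/\varepsilon)})$ | includes Gaussian, Laplacian |
| Karnin–Liberty [5] | $O(\sqrt d/\varepsilon)$ | Gaussian, data and queries in a ball of constant radius |
| Tai [6] | $O_d(1/\varepsilon)$, constant exponential in $d$ | Gaussian |
| Bozzai–Rothvoss [7] | $O(\varepsilon^{-1}\sqrt{d\log\log(1/\varepsilon)})$ | Gaussian, Laplacian, bounded data |
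| Bozzai–Rothvoss [7] | $2^{O(d)}\varepsilon^{-1}\sqrt{\log\log(1/\varepsilon)}$ | Laplacian |

Phillips and Tai [4] also proved the lower bound $\Omega(\min\{\sqrt d/\varepsilon,1/\varepsilon^2\})$ for the Gaussian and Laplacian kernels, and asked whether $O(\sqrt d/\varepsilon)$ is attainable. Cohen [8, §5] records this as open in September 2026. For the Laplacian kernel, even $O(1/\varepsilon)$ in a fixed dimension $d\ge2$ was open. We answer both questions.

### Results

Write $g_t(x)=e^{-t|x|^2/2}$. We treat two kinds of kernel.

* **(G)** The Gaussian kernel $K=g_1$.
* **(M)** Mixtures $K=\int_0^\infty g_t\,w(t)\,dt$, where $w\in C^1[0,\infty)$, $w(0)=0$, and $|w(t)|+|w'(t)|\le M(1+t)^{-1-\kappa}$ for some $M\ge1$ and $\kappa\in(0,1]$.

The Laplacian kernel $e^{-|x|}$ is of type (M), with $w(t)=(2\pi)^{-1/2}t^{-3/2}e^{-1/(2t)}$. So is the Matérn kernel of any order $\nu>0$, for which $w(t)\propto t^{-1-\nu}e^{-1/(2t)}$. A linear change of variables covers every bandwidth and covariance.

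Throughout, $C$ and $c$ denote positive constants that may change from line to line. They are absolute in case (G) and depend only on $M,\kappa$ in case (M).

**Theorem 1.** Let $K$ be of type (G) or (M). For every $d\ge1$ and every finite $P\subset\mathbb R^d$ there is $\chi\in\{-1,1\}^P$ with
$$\Big|\sum_{p}\chi(p)\Big|\le1,\qquad \sup_{y\in\mathbb R^d}\Big|\sum_{p}\chi(p)K(p-y)\Big|\le C\sqrt d .$$

**Corollary 2.** For these kernels and $0<\varepsilon<1$, every $P$ has an $\varepsilon$-coreset of size at most $C\sqrt d/\varepsilon$. For the Gaussian and Laplacian kernels, the worst-case optimal size is $\Theta(\min\{\sqrt d/\varepsilon,1/\varepsilon^2\})$.

*Proof.* Let $n=|P|\ge2$. Choose the overall sign of $\chi$ so that $e=\sum_p\chi(p)\in\{0,1\}$, and put $P^+=\chi^{-1}(1)$. Then $|P^+|=\lceil n/2\rceil\le 2n/3$ and
$$\mathrm{kde}_{P^+}(y)-\mathrm{kde}_P(y)=\frac{\sum_p\chi(p)K(p-y)-e\,\mathrm{kde}_P(y)}{n+e}.$$
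This is at most $C\sqrt d/n$ in absolute value. Repeat until at most $m$ points remain. The errors form a geometric series and sum to at most $C\sqrt d/m$. The last assertion follows by combining this with [3] and [4]. ∎

The exponential kernel on the sphere and the Hellinger kernel are Gaussian kernels restricted to a sphere. They therefore have coresets of size $O(\sqrt d/\varepsilon)$ for every bandwidth, which removes the logarithmic factor in the bandwidth from the bound in [7].

Corollary 2 also applies to the kernel distance $D_K$ of [1] between uniform probability measures. Replacing both point sets by $\varepsilon$-coresets changes each of the three averages defining $D_K^2$ by at most $2\varepsilon$. Hence $D_K^2$ changes by at most $8\varepsilon$, simultaneously for all rigid motions of either set.

Theorem 1 is an existence theorem. We do not claim a polynomial-time construction.

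### Method and credit

We order the points and subtract from each one its ridge regression on the earlier points. Rounding in such a triangular basis goes back to Babai [9] and also underlies the Gram–Schmidt walk [10].

In this basis, a query is expensive only when its ridge regression weights are large (§4). Such queries are rare (§3). For the Gaussian kernel we prove this by showing that they can be recovered from very noisy observations, which bounds their entropy.

The rounding step (§5) adapts the proof by Karingula and Lovett [11] of the theorem of Guo, Fang and Lu [12] that settled the Komlós conjecture. The use of Fisher information in this setting is due to Smirnov and Vershynin (see [11]) and also appears in [13]. We finish by chaining (§6), which Bozzai and Rothvoss [7] applied to this problem.

**Notation.** A *cube* is a set $Q=k+[0,1)^d$ with $k\in\mathbb Z^d$. We write $K_y=K(\cdot-y)$ and $\langle b,f\rangle=\sum_pb(p)f(p)$. The letter $\xi$ denotes a standard Gaussian vector in $\mathbb R^d$, and $\|\cdot\|_{\rm HS}$ is the Euclidean norm of a matrix or tensor.

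## 2. An auxiliary kernel

Define a probability measure $\mu$ on $(0,\infty)$ as follows.

* In case (G), put $s=1/(2\sqrt d)$. Let $\mu$ have density $s^{-1}e^{-(t-1+s)/s}$ on $[1-s,\infty)$.
* In case (M), let $\mu$ have density $m(t)=\kappa(1+t)^{-1-\kappa}$.

Let $A=\int g_t\,d\mu(t)$, so that $A(0)=1$. For finitely supported $b$ put $\|b\|_A^2=\sum_{p,q}b(p)b(q)A(p-q)$. Let $\mathcal H$ be the reproducing kernel Hilbert space of $A$. Thus $\|f\|_{\mathcal H}$ is the least constant such that $|\langle b,f\rangle|\le\|b\|_A\|f\|_{\mathcal H}$ for all such $b$. Define $\|b\|_{g_t}$ and $\mathcal H_t$ in the same way. By Cauchy–Schwarz,
$$\Big\|\int f_t\,d\mu(t)\Big\|_{\mathcal H}^2\le\int\|f_t\|_{\mathcal H_t}^2\,d\mu(t).\tag{1}$$

**Lemma 3.**

(a) We have $\|K_y\|_{\mathcal H}\le C$, and $\|K_y-K_{y'}\|_{\mathcal H}\le C|y-y'|^c$ when $|y-y'|\le1$. Also $\mu(T,\infty)\le CT^{-c}$ for $T\ge1$.

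(b) With $L=6\sqrt d$ in case (G) and $L=C$ in case (M), the function $(|x|^2+L)A(x)$ is positive definite, and $\big\||\cdot-y|^2K_y\big\|_{\mathcal H}\le L$.

(c) For each $\delta\in(0,1]$ there is a kernel $K^\delta$ such that $\|K_y-K^\delta_y\|_{\mathcal H}\le\delta$ for all $y$, and for all $b$,
$$\sum_Q\sup_{y\in Q}\langle b,K_y^\delta\rangle^2\le(2/\delta)^{Cd}\|b\|_A^2 .$$

(d) In case (G), $\|b\|_{g_1}\le4\|b\|_A$ for all $b$.

*Proof.* Choose any point $y_Q$ in each cube. The Gram matrix $(g_t(y_Q-y_{Q'}))$ has row sums at most $(3+2\sum_{k\ge1}e^{-tk^2/2})^d$, and this bounds its operator norm. Hence
$$\sum_Q\sup_{y\in Q}\langle b,g_t(\cdot-y)\rangle^2\le\big(3+\sqrt{2\pi/t}\big)^d\|b\|_{g_t}^2.\tag{2}$$
We also use $\|g_t(\cdot-y)-g_t(\cdot-y')\|_{\mathcal H_t}^2\le\min\{2,t|y-y'|^2\}$. The tail bound for $\mu$ is immediate in both cases.

*Case (G).* The function $g_t$ is the Fourier transform of the $N(0,tI)$ density $\varphi_t$. Let $t$ be random with $1/t$ uniform on $[1-s/2,1+s/2]$. Its density is at most $2/s$ and is supported in $[1-s,1+s]$. On that interval $\mu$ has density at least $e^{-2}/s$. Since $\mathbb E[1/t]=1$, for every $x$ we have
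$$\mathbb E\log\frac{\varphi_t(x)}{\varphi_1(x)}=\frac d2\,\mathbb E\log\frac1t\ge\frac d4\log(1-s^2/4)\ge-\frac1{32}.$$
Jensen's inequality gives $\int\varphi_t\,d\mu\ge\frac12e^{-2-1/32}\varphi_1\ge\varphi_1/16$. This proves (d), and hence (a). Together with (2), it proves (c) with $K^\delta=K$.

For a symmetric matrix $Z$ we have $\langle x,Zx\rangle g_1(x)=\mathbb E[(\operatorname{tr}Z-\langle\xi,Z\xi\rangle)e^{i\langle\xi,x\rangle}]$. Cauchy–Schwarz and (d) give
$$\big\|\langle\cdot-y,Z(\cdot-y)\rangle K_y\big\|_{\mathcal H}\le4\sqrt2\,\|Z\|_{\rm HS}.\tag{3}$$
Moreover $A(x)=g_{1-s}(x)/(1+s|x|^2/2)$, so $(|x|^2+4\sqrt d)A(x)=4\sqrt d\,g_{1-s}(x)$. This identity and (3) with $Z=I$ prove (b).

*Case (M).* Part (a) follows from (1), since $|w|\le Cm$ and $\int t^{\kappa/2}d\mu<\infty$.

Since $|x|^2g_t=-2\partial_tg_t$, integration by parts gives
$$|x|^2A=2m(0)+2\int g_t\,m'(t)\,dt,\qquad |x|^2K=2\int g_t\,w'(t)\,dt .$$
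Now (b) follows from $m'\ge-2m$, $|w'|\le Cm$ and (1).

For (c), take $K^\delta=\int_{t_0}^\infty g_t\,w(t)\,dt$ with $t_0=(\kappa\delta/M)^2$. By (1), $\|K_y-K_y^\delta\|_{\mathcal H}\le\delta$. Also $\langle b,K^\delta_y\rangle^2\le C\int_{t_0}^\infty\langle b,g_t(\cdot-y)\rangle^2d\mu(t)$, and we apply (2). ∎

## 3. Few queries have large regression weights

Fix $\lambda=10^{-5}$. For $S\subseteq P$ define
$$D_S=I+\lambda\,(A(p-q))_{p,q\in S},\qquad\alpha_S(y)=D_S^{-1}(K_y|_S),\qquad W_S(y)=|\alpha_S(y)|^2 .$$

**Proposition 4.** Suppose $S$ has at most $N$ points in each cube, and let $0<\eta\le1$. For every cube $Q$, the set $\{y\in Q:W_S(y)\ge\eta\}$ can be covered by $N(2/\eta)^{Cd}$ unit balls.

The proof occupies this section. Drop the subscript $S$, write $k=K_y|_S$, and put
$$G(y)=k^{\mathsf T}D^{-1}k=\langle\alpha,k\rangle=W+\lambda\|\alpha\|_A^2 .$$
Since $\lambda\|\alpha\|_A^2\le G\le C\|\alpha\|_A$, both $\|\alpha\|_A$ and $G$ are at most $C$.

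### Step 1: localization

For $v\in\mathbb R^d$ let $X_v$ be the diagonal matrix with entries $\langle v,p-y\rangle$, $p\in S$. Define a positive semidefinite $d\times d$ matrix $E$ by $v^{\mathsf T}Ev=(X_v\alpha)^{\mathsf T}D(X_v\alpha)$.

Use $2\langle p-y,q-y\rangle=|p-y|^2+|q-y|^2-|p-q|^2$, the identity $D\alpha=k$, and Lemma 3(b). They give
$$\operatorname{tr}E=\sum_p\alpha(p)|p-y|^2K(p-y)-\frac\lambda2\sum_{p,q}\alpha(p)\alpha(q)|p-q|^2A(p-q)\le CL.\tag{4}$$
Since $D\succeq I$, we also have $\operatorname{tr}E\ge\sum_p\alpha(p)^2|p-y|^2$. So $W(y)\ge\eta$ forces $y$ to lie within distance $r=\sqrt{CL/\eta}$ of $S$.

The cubes within distance $r$ of $Q$ lie in a ball of radius $r+2\sqrt d$, whose volume is at most $(C(1+r/\sqrt d))^d\le(2/\eta)^{Cd}$. It therefore suffices to prove the following.

> $(*)$ In any ball of radius $r$, the set $\{W\ge\eta\}$ can be covered by $(2/\eta)^{Cd}$ unit balls.

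In case (M) we have $r\le C/\sqrt\eta$, so $(*)$ holds for the whole ball. For the rest of the section we are in case (G), where $r^2=C\sqrt d/\eta$.

### Step 2: $G$ is strongly concave in most directions

Let $\mathcal C$ be the closed convex set of symmetric matrices $H$ with $H\preceq-\eta I$. We will show that $\nabla^2G(y)$ is close to $\mathcal C$ whenever $W(y)\ge\eta$.

Fix a unit vector $v$. Differentiating in $y$ gives $\partial_vk=X_vk$ and $\partial_v^2k=X_v^2k-k$. Hence
$$\tfrac12\partial_v^2G=(X_vk)^{\mathsf T}D^{-1}(X_vk)+v^{\mathsf T}Rv-G,\tag{5}$$
where $R=\sum_p\alpha(p)K(p-y)(p-y)(p-y)^{\mathsf T}$. By (3), $\|R\|_{\rm HS}\le C$.

Put $\ell(x)=\langle v,x-y\rangle$, and let $\partial_v^q$ denote differentiation in $q$ along $v$. Then $\ell(x)g_t(x-q)=(\ell(q)+t^{-1}\partial_v^q)g_t(x-q)$. By the reproducing property,
$$\big\langle \ell g_t(\cdot-q),\,\ell g_t(\cdot-q')\big\rangle_{\mathcal H_t}=(\ell(q)+t^{-1}\partial_v^q)\big[\ell(q)g_t(q-q')\big]=\big(\ell(q)\ell(q')+t^{-1}\big)g_t(q-q').$$
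Since $\mu$ is supported on $t\ge1-s$, (1) shows that the function $h=\ell\sum_q\alpha(q)A(\cdot-q)$ satisfies
$$\|h\|_{\mathcal H}^2\le\|X_v\alpha\|_A^2+\|\alpha\|_A^2/(1-s).$$

Now $X_vk=X_vD\alpha=X_v\alpha+\lambda h|_S$. For every $b\in\mathbb R^S$, Cauchy–Schwarz gives $\langle b,X_vk\rangle^2\le(b^{\mathsf T}Db)\,(|X_v\alpha|^2+\lambda\|h\|_{\mathcal H}^2)$. Therefore
$$(X_vk)^{\mathsf T}D^{-1}(X_vk)\le v^{\mathsf T}Ev+\frac{G-W}{1-s}\le v^{\mathsf T}Ev+G-W+2sG .$$
Substitute this into (5), and write $R_+$ for the positive part of $R$. We obtain
$$\nabla^2G\preceq-2WI+Z,\qquad Z=2E+2R_++4sGI\succeq0,\qquad\operatorname{tr}Z\le C\sqrt d.\tag{6}$$
The trace bound uses (4), $\operatorname{tr}R_+\le\sqrt d\,\|R\|_{\rm HS}$, and $sd=\sqrt d/2$.

### Step 3: derivative bounds

We claim that for all $y$ and all $j\ge1$,
$$|\nabla G|\le C,\qquad\|\nabla^2G\|_{\rm op}\le C,\qquad\|\nabla^jG\|_{\rm HS}^2\le C^j\,j!\,d^{j/2}.\tag{7}$$

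Let $\Psi_m$ be the $|S|\times d^m$ matrix whose row $p$ is $g_1(p-y)(p-y)^{\otimes m}/\sqrt{m!}$. Then
$$K_{y+u}|_S=e^{-|u|^2/2}\sum_{m\ge0}\frac{\Psi_mu^{\otimes m}}{\sqrt{m!}},\qquad\sum_m\Psi_m\Psi_m^{\mathsf T}=(g_1(p-q))_{p,q}\preceq CD,$$
where the last inequality is Lemma 3(d). So $\Psi_m^{\mathsf T}D^{-1}\Psi_n$ has operator norm at most $C$. Its rank is at most $d^{\min(m,n)}\le d^{(m+n)/2}$.

The part of $G(y+u)$ of degree $j$ in $u$ is
$$\sum_{2l+m+n=j}\Big\langle\frac{(-1)^l\,I^{\otimes l}\otimes\Psi_m^{\mathsf T}D^{-1}\Psi_n}{l!\sqrt{m!\,n!}},\;u^{\otimes j}\Big\rangle .$$
Each term is at most $C|u|^j$ in absolute value, which gives the first two bounds in (7).

There are at most $(j+1)^2$ tensors in the sum. Each has squared norm at most $Cd^{j/2}/(l!^2m!\,n!)\le C4^jd^{j/2}/j!$. Since $\nabla^jG(y)$ is $j!$ times the symmetrization of their sum, the third bound follows.

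Suppose $W(y)\ge\eta$. By (6), the positive eigenvalues of $\nabla^2G(y)+\eta I$ sum to at most $C\sqrt d$. By (7), each is at most $C$. Thus
$$\operatorname{dist}_{\rm HS}(\nabla^2G(y),\mathcal C)^2\le C\sqrt d.\tag{8}$$

### Step 4: denoising

Let $Y$ be a finitely supported random vector, independent of $\xi$, with values in $\{W\ge\eta\}$. Put
$$Y_\gamma=Y+\xi/\sqrt\gamma,\qquad \operatorname{mmse}(\gamma)=\mathbb E\,\big|Y-\mathbb E[Y\mid Y_\gamma]\big|^2 .$$
We claim that for a large enough constant $C_1$,
$$\operatorname{mmse}(\gamma)\le C\eta^{-2}\big(1+d^{3/2}/\gamma^2\big)\qquad\text{whenever }\gamma\ge C_1\sqrt d.\tag{9}$$
It suffices to exhibit a randomized estimator with this error. Ours is a single Newton step.

Put $\tau^2=2/\gamma$. Adding and subtracting a fresh copy of the noise turns $Y_\gamma$ into two observations $Y_\pm=Y+\tau\xi_\pm$. Here $\xi_+$ and $\xi_-$ are independent standard Gaussian vectors, independent of $Y$.

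The function $G$ is a finite linear combination of translates of $e^{-|y|^2}$, and $\tau^2<1/2$. So there is a finite linear combination $F$ of Gaussians with $\mathbb EF(y+\tau\xi)=G(y)$ for all $y$.

For a vector-valued Schwartz function $f$, the degree-$j$ term in the Hermite expansion of $f(y+\tau\xi)$ has squared $L^2$ norm $\tau^{2j}\|\mathbb E\nabla^jf(y+\tau\xi)\|_{\rm HS}^2/j!$. We apply this to $\nabla F$ and $\nabla^2F$, using $\mathbb E\nabla^jF(y+\tau\xi)=\nabla^jG(y)$.

Condition on $Y=y$ and write $H=\nabla^2G(y)$. Then $\nabla F(Y_+)=\nabla G(y)+\tau H\xi_++\zeta$, where
$$\mathbb E|\zeta|^2=\sum_{j\ge2}\frac{\tau^{2j}}{j!}\|\nabla^{j+1}G(y)\|_{\rm HS}^2\le C\tau^4d^{3/2}.$$
Likewise,
$$\mathbb E\|\nabla^2F(Y_-)-H\|_{\rm HS}^2=\sum_{j\ge1}\frac{\tau^{2j}}{j!}\|\nabla^{j+2}G(y)\|_{\rm HS}^2\le C\tau^2d^{3/2}.$$
Both series are summed using (7) and the smallness of $\tau^2\sqrt d\le2/C_1$.

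Let $\hat H$ be the Hilbert–Schmidt projection of $\nabla^2F(Y_-)$ onto $\mathcal C$. Then $\|\hat H^{-1}\|_{\rm op}\le1/\eta$. Projection is 1-Lipschitz, so (8) gives $\mathbb E\|\hat H-H\|_{\rm HS}^2\le C(\sqrt d+\tau^2d^{3/2})$.

The estimator $\hat Y=Y_+-\hat H^{-1}\nabla F(Y_+)$ satisfies
$$\hat Y-y=\hat H^{-1}\big[\tau(\hat H-H)\xi_+-\nabla G(y)-\zeta\big].$$
Since $\hat H$ is independent of $\xi_+$, we get $\mathbb E|\hat Y-y|^2\le C\eta^{-2}(\tau^2\sqrt d+\tau^4d^{3/2}+1)$. This proves (9).

### Step 5: from denoising to covering

Take a maximal 1-separated subset of $\{W\ge\eta\}$ in a ball of radius $r$. Let $J$ be its size, which we may assume is positive, and let $Y$ be uniform on it. Let $\mathcal I(\gamma)$ be the mutual information between $Y$ and $Y_\gamma$. We use three facts:

* the identity $\mathcal I'(\gamma)=\frac12\operatorname{mmse}(\gamma)$ of Guo, Shamai and Verdú [14];
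* the Gaussian channel capacity bound $\mathcal I(\gamma)\le\frac d2\log(1+\gamma r^2/d)$;
* the trivial bound $\operatorname{mmse}(\gamma)\le d/\gamma$.

Put $\gamma_0=C_1\sqrt d/\eta^2$. Then $\mathcal I(\gamma_0)\le\frac d2\log(1+C/\eta^3)$. If $\gamma_0<\eta^2d$, then (9) gives
$$\int_{\gamma_0}^{\eta^2d}\operatorname{mmse}(\gamma)\,d\gamma\le C\eta^{-2}\big(\eta^2d+d^{3/2}/\gamma_0\big)\le Cd .$$
Finally, $\int_{\eta^2d}^d\operatorname{mmse}(\gamma)\,d\gamma\le2d\log(1/\eta)$. Since $\mathcal I$ is nondecreasing, in all cases $\mathcal I(d)\le Cd\log(2/\eta)$.

With probability at least $3/4$ we have $|Y_d-Y|\le2$. A ball of radius 2 contains at most $5^d$ points of a 1-separated set. As in Fano's inequality, the conditional entropy of $Y$ given $Y_d$ is therefore at most $\log2+d\log5+\frac14\log J$. Hence
$$\tfrac34\log J\le\mathcal I(d)+\log2+d\log5 ,$$
so $J\le(2/\eta)^{Cd}$. By maximality, the unit balls around these $J$ points cover the set. This proves $(*)$ and Proposition 4. ∎

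## 4. A triangular basis in which the queries have small entropy

Let $B=D_P+\lambda\mathbf 1\mathbf 1^{\mathsf T}$, and write $B_S$ for its principal submatrices, with $\det B_\emptyset=1$. Define
$$v(p\mid S)=\min\{b^{\mathsf T}Bb:\ b(p)=1,\ \operatorname{supp}b\subseteq S\cup\{p\}\}=\frac{\det B_{S\cup\{p\}}}{\det B_{S\setminus\{p\}}}.$$
This quantity lies in $[1,1+2\lambda]$ and does not increase when $S$ grows.

**Lemma 5.** There are sets $S_u\subseteq P$, indexed by the dyadic rationals $u\in[0,1]$ and decreasing in $u$, with $S_0=P$, $S_1=\emptyset$, and the following property. For every dyadic interval $[u,u+\theta]$ and every $p\in S_u\setminus S_{u+\theta}$,
$$v(p\mid S_u)\ge1+2\lambda u,\qquad v(p\mid S_{u+\theta})\le1+2\lambda(u+\theta).\tag{10}$$

*Proof.* Condition (10) holds for $[0,1]$. Suppose it holds for $[u,u+\theta]$, and let $u'$ be the midpoint. Choose $S_{u'}$ to maximize $\det B_S/(1+2\lambda u')^{|S|}$ subject to $S_{u+\theta}\subseteq S\subseteq S_u$.

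Deleting one point shows that $v(p\mid S_{u'})\ge1+2\lambda u'$ for $p\in S_{u'}\setminus S_{u+\theta}$. Adding one point shows the reverse inequality for $p\in S_u\setminus S_{u'}$. So (10) holds for both halves. ∎

Fix a total order $\prec$ on $P$ in which every $S_u$ is an initial segment. Let $b^p\in\mathbb R^P$ be the minimizer defining $v(p\mid\{q:q\prec p\})$. For $p$ as in (10), the set of predecessors of $p$ contains $S_{u+\theta}$ and is contained in $S_u$. Hence
$$\sum_{q\ne p}b^p(q)^2+\lambda\|b^p\|_A^2+\lambda\langle b^p,\mathbf 1\rangle^2=(b^p)^{\mathsf T}Bb^p-1\le2\lambda(u+\theta)\le2\lambda.\tag{11}$$

**Lemma 6.** For $\theta=2^{-j}$, the set $S_\theta$ has at most $(2/\theta)^{Cd}$ points in each cube.

*Proof.* Let $S=S_\theta\cap Q$ and $n=|S|\ge1$. By (10), each $p\in S_\theta$ satisfies $v(p\mid\{q:q\prec p\})\ge1+2\lambda\theta$. By monotonicity of $v$,
$$\det B_S=\prod_{p\in S}v(p\mid\{q\in S:q\prec p\})\ge(1+2\lambda\theta)^n\ge e^{\lambda\theta n}.$$

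For an upper bound, move the origin to the centre of $Q$, so that $|p|^2\le d/4$ on $S$. Let $T\ge1$ and $k=\lceil3Td\rceil$. Let $V\subseteq\mathbb R^S$ consist of the restrictions of polynomials of degree less than $k$. Then $\mathbf 1\in V$, and $N:=\dim V\le\binom{k+d}d\le(CT)^d$.

We have $A(x)=\mathbb Ee^{i\langle\omega,x\rangle}$, where $\omega=\sqrt t\,\xi$ and $t\sim\mu$ is independent of $\xi$. Put
$$\phi_p=e^{i\langle\omega,p\rangle}-\mathbf 1_{t\le T}\sum_{l<k}\frac{(i\langle\omega,p\rangle)^l}{l!}.$$
For $b\in V^\perp$ we have $\|b\|_A^2=\mathbb E|\sum_pb(p)\phi_p|^2$. Taylor's theorem gives
$$\mathbb E|\phi_p|^2\le\mu(T,\infty)+\frac{(2k-1)!!\,(Td/4)^k}{k!^2}\le CT^{-c}+\Big(\frac{eTd}{2k}\Big)^k\le CT^{-c}+2^{-T}.$$
This is at most $\theta/2$ for $T=(2/\theta)^C$.

So the compression of $B_S-I$ to $V^\perp$ has trace at most $\lambda\theta n/2$. Its compression to $V$ has trace at most $2\lambda n\le n$. By Fischer's determinant inequality and the AM–GM inequality,
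$$\det B_S\le(1+n/N)^Ne^{\lambda\theta n/2}\le e^{\sqrt{nN}+\lambda\theta n/2}.$$
Comparing the two bounds gives $n\le4N/(\lambda\theta)^2$. ∎

We now build the norm in which we will chain. Let $j\ge0$ and $\theta=2^{-j}$, and let $[u,u+\theta]$ be the dyadic interval with $p\in S_u\setminus S_{u+\theta}$. Define $\tilde b^{p,j}\in\mathbb R^P$ as follows.

* If $u>0$, let $\tilde b^{p,j}=v(p\mid S_u)B_{S_u}^{-1}e_p$, extended by zero. This is the minimizer defining $v(p\mid S_u)$.
* If $u=0$, let $\tilde b^{p,j}=0$.

The difference $r^{p,j}=b^p-\tilde b^{p,j}$ satisfies
$$\|r^{p,j}\|_A^2\le2\cdot2^{-j}.\tag{12}$$
For $u=0$ this is (11). For $u>0$, the vector $b^p$ is feasible in the problem defining $v(p\mid S_u)$. Pythagoras' theorem, (10) and (11) then give
$$\lambda\|r^{p,j}\|_A^2\le(r^{p,j})^{\mathsf T}Br^{p,j}=(b^p)^{\mathsf T}Bb^p-v(p\mid S_u)\le2\lambda\theta .$$

Define a positive definite matrix $\Gamma$ on $\mathbb R^P$, and the dual norm, by
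$$z^{\mathsf T}\Gamma z=|z|^2+\sum_{j\ge0}2^{j/2}\Big\|\sum_pz(p)\,r^{p,j}\Big\|_A^2,\qquad\|a\|_*=(a^{\mathsf T}\Gamma^{-1}a)^{1/2}.$$
By (12) the series converges and $\Gamma_{pp}\le1+2\sum_j2^{-j/2}<8$.

For a function $f$, define $\hat f\in\mathbb R^P$ by $\hat f(p)=\langle b^p,f\rangle$. From the definition of $\Gamma$,
$$\|a\|_*\le|a|,\qquad\big\|(\langle r^{p,j},f\rangle)_p\big\|_*\le2^{-j/4}\|f\|_{\mathcal H},\qquad\|\hat f\|_*\le\|f\|_{\mathcal H}.\tag{13}$$
The third inequality is the case $j=0$ of the second, since $r^{p,0}=b^p$.

**Proposition 7.** For every cube $Q$ and $\delta\in(0,1]$, the set $\{\hat K_y:y\in Q\}$ contains a $\delta$-net for $\|\cdot\|_*$ of size at most $(2/\delta)^{Cd}$.

*Proof.* After rescaling $\delta$, it suffices to cover the set by $(2/\delta)^{Cd}$ balls of radius $C\delta$. By Lemma 3(a) and (13), the image of any Euclidean unit ball under $y\mapsto\hat K_y$ has such a cover.

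Choose $\theta=2^{-j}\in(\delta^4/2,\delta^4]$. If $\theta<1/d$, then $Q$ has diameter at most $\theta^{-1/2}$. It is then covered by $(2/\delta)^{Cd}$ unit balls, and we are done.

Assume $\theta\ge1/d$, and let $u$ range over $\theta,2\theta,\dots,1-\theta$. Call $y\in Q$ *exceptional* if $W_{S_u}(y)\ge\theta^4$ for some such $u$. Since $S_u\subseteq S_\theta$, Lemma 6 and Proposition 4 cover the exceptional points by $(2/\delta)^{Cd}$ unit balls. So their images have the required cover.

Let $\Delta_u:\mathbb R^{S_u}\to\mathbb R^P$ multiply each coordinate $p\in S_u\setminus S_{u+\theta}$ by $v(p\mid S_u)\le2$ and set all other coordinates to zero. Then
$$\hat K_y=(\langle r^{p,j},K_y\rangle)_p+\sum_u\Delta_uB_{S_u}^{-1}(K_y|_{S_u}).$$
By (13), the first term has norm at most $C\delta$.

Since $B_S=D_S+\lambda\mathbf 1\mathbf 1^{\mathsf T}$, the vector $B_S^{-1}(K_y|_S)$ differs from $\alpha_S(y)$ by a multiple of $D_S^{-1}\mathbf 1$. If $y$ is not exceptional, then $\sum_u|\Delta_u\alpha_{S_u}(y)|\le2\theta$. Thus $\hat K_y$ is within $C\delta$ of the span of the vectors $\Delta_uD_{S_u}^{-1}\mathbf 1$.

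This span does not depend on $y$ and has dimension at most $1/\theta\le d$. Since $\|\hat K_y\|_*\le C$, the images of the non-exceptional points are covered by $(C/\delta)^d$ balls of radius $C\delta$. ∎

## 5. Adaptive rounding

Fix arbitrary functions $\sigma_i:\mathbb R^{i-1}\to[-\frac12,\frac12]$ for $1\le i\le n$. Call $z\in\mathbb R^n$ *admissible* if
$$z_i+\sigma_i(z_1,\dots,z_{i-1})\in\{-1,1\}\quad\text{for all }i.$$
There are exactly $2^n$ admissible vectors. The next lemma is the splitting argument of [11], with the observation that it tolerates the shifts $\sigma_i$. We write $\nu+v$ for the translate of a measure $\nu$.

**Lemma 8.** Let $\nu$ be a probability measure on $\mathbb R^N$ with finite first moment and mean $\bar x$, supported in a closed convex set $\mathcal K$. Suppose $d_{\rm TV}(\nu,\nu+5v_i)\le1/5$ for $i=1,\dots,n$. Then $\bar x+\sum_iz_iv_i\in\mathcal K$ for some admissible $z$.

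*Proof.* We use induction on $n$, for all $N$ at once. The case $n=0$ is clear.

Put $\omega=\frac52v_n$ and $\nu_\pm=\nu\pm\omega$. Define a probability measure on $\mathbb R^{N+1}$ by
$$\nu'=\tfrac12\max(\nu_+,\nu_-)\otimes\delta_0+\tfrac12\min(\nu_+,\nu_-)\otimes\delta_1 .$$
Its mean is $(\bar x,\beta)$, where $\beta=\frac12(1-d_{\rm TV}(\nu_+,\nu_-))\ge2/5$. Sorting a pair of numbers is an $\ell_1$ contraction, so $d_{\rm TV}(\nu',\nu'+(5v_i,0))\le1/5$ for $i<n$. The measure $\nu'$ is supported in the closed convex set
$$\mathcal K'=\{(x,b):\ 0\le b\le1,\text{ and for some }|a|\le1-b\text{ both points }x+(a\pm b)\omega\text{ lie in }\mathcal K\}.$$

By induction there is an admissible $(z_1,\dots,z_{n-1})$ such that $x=\bar x+\sum_{i<n}z_iv_i$ satisfies $(x,\beta)\in\mathcal K'$. Hence $x+z_nv_n\in\mathcal K$ for all $z_n$ in some closed subinterval of $[-\frac52,\frac52]$ of length $5\beta\ge2$.

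Write $\sigma=\sigma_n(z_1,\dots,z_{n-1})$. Removing the two points $\pm1-\sigma$ from $[-\frac52,\frac52]$ leaves three intervals, each of length at most 2 and none closed. So our subinterval contains one of these two points. Take it as $z_n$. ∎

**Lemma 9.** Let $\Gamma$ be an $n\times n$ positive definite matrix with diagonal entries at most 8, and let $\|a\|_*^2=a^{\mathsf T}\Gamma^{-1}a$. Let $(a_i)$ be a countable family of nonzero vectors in $\mathbb R^n$ such that
$$\sum_i\exp\Big(-\frac1{8\|a_i\|_*^2}\Big)\,a_i(p)^2\le2\qquad\text{for every coordinate }p.\tag{14}$$
Then some admissible $z$ satisfies $|\langle a_i,z\rangle|\le100$ for all $i$.

*Proof.* There are finitely many admissible vectors, so we may assume that the family is finite.

Let $\psi(x)$ equal $1$ for $|x|\le\frac12$, equal $\cos^2(\pi(|x|-\frac12))$ for $\frac12\le|x|\le1$, and vanish elsewhere. This function is even and log-concave, and its derivative is Lipschitz. With $V=-\log\psi$, we have $\psi V''=2\pi^2\mathbf 1_{1/2<|x|<1}$ almost everywhere on $(-1,1)$. Consider the symmetric probability density
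$$\rho(z)\propto e^{-z^{\mathsf T}\Gamma z/2}\prod_i\psi(\langle a_i,z\rangle).$$
It has a Lipschitz gradient and Gaussian decay, so $\int\partial_p^2\rho=0$. Therefore
$$\int_{\rho>0}\frac{(\partial_p\rho)^2}\rho=\mathbb E_\rho[-\partial_p^2\log\rho]=\Gamma_{pp}+\sum_ia_i(p)^2\,\mathbb E_\rho V''(\langle a_i,z\rangle).$$

Under $\rho$, the variable $\langle a_i,z\rangle$ has density proportional to $\psi\varphi h$. Here $\varphi(x)=\exp(-x^2/(2\|a_i\|_*^2))$, and $h(x)$ is the Gaussian conditional expectation of $\prod_{k\ne i}\psi(\langle a_k,z\rangle)$ given $\langle a_i,z\rangle=x$.

Marginals of log-concave functions are log-concave, by Prékopa's theorem. So $h$ is even and log-concave, and hence nonincreasing on $[0,\infty)$. Comparing the integrands at $x+\frac12$ and at $x$ gives
$$\mathbb E_\rho V''(\langle a_i,z\rangle)\le2\pi^2\,\frac{\int_{1/2}^1\varphi h}{\int_0^{1/2}\varphi h}\le2\pi^2\exp\Big(-\frac1{8\|a_i\|_*^2}\Big).$$

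By (14) and Cauchy–Schwarz, $\|\partial_p\rho\|_1\le\sqrt{8+4\pi^2}<7$. Let $\nu$ be the law of $100z$ for $z\sim\rho$. Then
$$d_{\rm TV}(\nu,\nu+5e_p)\le\tfrac12\cdot\tfrac5{100}\cdot7<\tfrac15 .$$
Apply Lemma 8 with $v_p=e_p$, $\bar x=0$ and $\mathcal K=\{z:|\langle a_i,z\rangle|\le100\text{ for all }i\}$. ∎

## 6. Proof of Theorem 1

We look for the colouring in the form $\chi=\sum_pz(p)\,b^p$. Then
$$\chi(q)=z(q)+\sum_{p\succ q}z(p)b^p(q),\qquad\langle\chi,f\rangle=\langle z,\hat f\rangle.\tag{15}$$
List the coordinates of $z$ in decreasing $\prec$-order. Let $\sigma_q$ be the sum $\sum_{p\succ q}z(p)b^p(q)$, clipped to $[-\frac12,\frac12]$. It depends only on coordinates listed before $q$.

We apply Lemma 9 with the matrix $\Gamma$ of §4 and the following three families of vectors. Zero vectors are omitted.

**Shift vectors.** For each $q\in P$, take $a_q(p)=200\,b^p(q)$ for $p\ne q$, and $a_q(q)=0$. By (11), these contribute at most $200^2\cdot2\lambda=0.8$ to (14).

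**The balance vector.** Take $\hat{\mathbf 1}/2$. By (11), it contributes at most $1/2$.

**Chaining vectors.** Let $K^{(j)}$ be the kernel of Lemma 3(c) with $\delta=2^{-j}$. By Proposition 7, each cube $Q$ has a subset $N_j(Q)$ of size at most $e^{Cd(j+1)}$ whose image is a $2^{-j}$-net of $\{\hat K_y:y\in Q\}$. For each cube $Q$ define *links* as follows.

* A link of level 0 is a function $K^{(0)}_x$ with $x\in N_0(Q)$.
* A link of level $j\ge1$ is a function $K_x^{(j)}-K_{x'}^{(j-1)}$, where $x\in N_j(Q)$, $x'\in N_{j-1}(Q)$ and $\|\hat K_x-\hat K_{x'}\|_*\le3\cdot2^{-j}$.

By Lemma 3 and (13), there is a constant $C_2\ge1$ such that every link $f$ of level $j$ has $\|\hat f\|_*\le C_22^{-j}$.

Each cube has at most $e^{Cd(j+1)}$ links of level $j$. Since $\|b^p\|_A^2\le2$, Lemma 3(c) lets us sum over all cubes. For every $p$,
$$\sum_{f\text{ of level }j}\hat f(p)^2\le e^{C_3d(j+1)}.$$

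Put $\tau_j=\Lambda C_22^{-j}\sqrt{d(j+1)}$ with $\Lambda\ge1$, and take the vector $\hat f/\tau_j$ for every link $f$ of level $j$. The contribution of all these vectors to (14) is at most
$$\sum_{j\ge0}4^je^{(C_3-\Lambda^2/8)\,d(j+1)}.$$
This is at most $1/2$ if $\Lambda$ is a large enough constant.

**Conclusion.** The three contributions sum to less than 2, so Lemma 9 supplies an admissible $z$. The shift vectors give $|\sum_{p\succ q}z(p)b^p(q)|\le\frac12$ for every $q$. The clipping is therefore inactive, and (15) shows that $\chi\in\{-1,1\}^P$.

The balance vector gives $|\sum_p\chi(p)|\le200$. The chaining vectors give $|\langle\chi,f\rangle|\le100\tau_j$ for every link $f$ of level $j$.

Let $y\in\mathbb R^d$, and let $Q$ be its cube. Choose $y_j\in N_j(Q)$ with $\|\hat K_y-\hat K_{y_j}\|_*\le2^{-j}$. The functions $f_0=K_{y_0}^{(0)}$ and $f_j=K_{y_j}^{(j)}-K_{y_{j-1}}^{(j-1)}$ are links. Since $\|\hat K_y-\hat K^{(j)}_{y_j}\|_*\le2^{1-j}$, we have $\hat K_y=\sum_j\hat f_j$. Hence
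$$|\langle\chi,K_y\rangle|\le100\sum_{j\ge0}\tau_j\le C\sqrt d .$$

Finally, flip at most 100 signs to make $|\sum_p\chi(p)|\le1$. This changes $\langle\chi,K_y\rangle$ by at most $200\|K\|_\infty\le C$. ∎
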